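\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\PGSp}{\mathrm{PGSp}}
\newcommand{\Spin}{\mathrm{Spin}}
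\newcommand{\Std}{\mathrm{Std}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GSO}{\mathrm{GSO}}

\title[The multiplicity formula for the lift from $\PGL_2$ to $F_4$]
{Arthur's multiplicity formula for the exceptional lift from $\PGL_2$ to $F_4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a cuspidal representation of $\PGL_2$ over a number field. The exceptional theta correspondence attaches to $\pi$ a near equivalence class of representations of $F_4$. We determine the part of the discrete automorphic spectrum lying in this class, for the split group over any number field and for the definite group over any totally real field. It is multiplicity free and is given by Arthur's multiplicity formula. For the split group, the constant term reduces the problem to $\PGSp_6$, where the class consists of theta lifts from quaternion algebras. The definite group is then compared with the split group by the trace formula. The results are unconditional.
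\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a number field with ad\`ele ring $\A$, and let $G$ be a group of type $F_4$ over $k$. The dual pair
\[
\PGL_2\times F_4\subset E_7
\]
transfers representations of $\PGL_2$ to representations of $G$. The local transfer was determined by Karasiewicz and Savin \cite{KS} over $p$-adic fields, and by Savin \cite{Sav} for the split real group. Here we treat the global problem. We find all discrete automorphic representations of $G$ that agree almost everywhere with the transfer of a cusp form, and we find their multiplicities.

Fix a cuspidal automorphic representation $\pi$ of $\PGL_2(\A)$. The dual group $F_4(\C)$ contains $(\SL_2\times\Sp_6)/\mu_2$. Placing $\pi$ on the first factor, and Arthur's $\SL_2$ principally in the second, gives a parameter $\psi$ whose $26$-dimensional representation is
\[
\pi\boxtimes[6]\ \oplus\ [9]\ \oplus\ [5].
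\]
Here $[m]$ is the $m$-dimensional irreducible representation of $\SL_2$. Let $c_w$ be the resulting Satake parameter at an unramified place $w$. Define
\[
\cA_\pi(G)\subset L^2_{\mathrm{disc}}(G(k)\backslash G(\A))
\]
to be the sum of all irreducible subrepresentations having Satake parameter $c_w$ at almost all $w$. No condition is imposed at the other places.

The centralizer of $\psi$ has order two, and Arthur's sign character is trivial, since its value is $\epsilon(\frac12,\pi)^2$. In Section~\ref{sec:packets} we define, as Langlands quotients, a representation $\sigma_v^+$ of the split group over $k_v$ for each $v$, and a second representation $\sigma_v^-$ when $\pi_v$ is square-integrable. Let $\cE$ be the set of sign vectors $\eps=(\eps_v)$ such that
\[
\eps_v=+\ \text{ unless $\pi_v$ is square-integrable},\qquad \prod_v\eps_v=+.
\]
The group $G$ is split at all finite and complex places. At a real place it is split, of rank one, or compact. Write $V(n\varpi_4)$ for the irreducible representation of the compact group whose highest weight is $n$ times the highest short root.

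\begin{theorem}[The multiplicity formula]\label{thm:main}
Assume that $G$ is split or compact at each real place, and let $\Sigma$ be the set of compact places. If $k\neq\Q$, assume that $|\Sigma|\neq1$.
\begin{enumerate}
\item The space $\cA_\pi(G)$ is zero unless, for every $v\in\Sigma$, the representation $\pi_v$ is a discrete series of weight $2n_v+12$ with $n_v\geq0$.
\item If this condition holds, then
\[
\cA_\pi(G)\simeq\bigoplus_{\substack{\eps\in\cE\\ \eps_v=+\text{ for }v\in\Sigma}}
\Bigl(\bigotimes_{v\in\Sigma}V(n_v\varpi_4)\otimes\bigotimes_{v\notin\Sigma}\sigma_v^{\eps_v}\Bigr).
\]
The summands are irreducible and pairwise inequivalent.
\end{enumerate}
\end{theorem}

The hypotheses hold for the split group over every number field, and for the definite group over every totally real field. Thus Arthur's conjecture \cite{ArU} holds for $\psi$ on these groups.

Consider the definite group over $\Q$ and a newform of weight $2n+12$ with trivial character. If the newform is square-integrable at exactly $d\geq1$ primes, then its class consists of $2^{d-1}$ representations. If $d=0$, the class is a single representation. For eigenforms of level one, Shan \cite{Shan} proved that the theta lift to this group is nonzero. Theorem~\ref{thm:main} shows that his lift is irreducible and is the entire class.

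Our comparison also applies at places of rank one, where it computes an index rather than individual multiplicities. This has a geometric consequence.

\begin{corollary}\label{cor:betti}
Every compact manifold covered by the octonionic hyperbolic plane has a finite cover with a nonzero odd Betti number.
\end{corollary}

Section~\ref{sec:packets} fixes the Levi subgroups and defines the local packets.

Section~\ref{sec:sp6} solves the analogous problem for $\PGSp_6$. There the class consists of one representation for each quaternion algebra to which $\pi$ transfers.

Section~\ref{sec:split} treats the split group. The unramified members of the class are so small that the constant term along the Heisenberg parabolic is injective on $\cA_\pi(G)$. This gives the upper bound. Residues of Eisenstein series give the lower bound.

Section~\ref{sec:real} identifies the real members of the packets with cohomologically induced modules and computes their traces on pseudo-coefficients.

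Section~\ref{sec:trace} treats the other forms of $F_4$. A definite group has no Fourier expansions, so the preceding argument is not available. The key observation is that unitarity at a single finite place leaves only one endoscopic character at each real place. One discrete series of the split group then matches the compact form on this character, and the endoscopic terms cancel without being computed.

Section~\ref{sec:end} deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:betti}.

The models for Theorem~\ref{thm:main} are the work of Piatetski-Shapiro \cite{PS} on Saito--Kurokawa representations and that of Gan and Gurevich \cite{GG} on $G_2$. Dalal \cite{Dal} compared the split and definite forms of $G_2$ using pseudo-coefficients. We borrow several standard devices: Jacquet's argument for the square-integrability of residues, Langlands' separation of discrete and continuous measures \cite{LanBC}, regular Iwahori functions as used by Flicker, and summation over inner forms as used by Kottwitz and Arthur. We use neither the weighted fundamental lemma nor the endoscopic classification for classical groups. We do not obtain the full formula for groups of rank one at a real place, or for groups over $k\neq\Q$ with exactly one compact place.

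\section{The groups and the local packets}\label{sec:packets}

\subsection{Roots and Levi subgroups}

Let $G^*$ be the split group, with split maximal torus $T$ and Weyl group $W$. In an orthonormal basis, the long roots are $\pm e_i\pm e_j$, and the short roots are $\pm e_i$ and $\frac12(\pm e_1\pm e_2\pm e_3\pm e_4)$. The simple roots are
\[
\alpha_1=e_2-e_3,\quad\alpha_2=e_3-e_4,\quad\alpha_3=e_4,\quad
\alpha_4=\tfrac12(e_1-e_2-e_3-e_4).
\]
Thus $\rho=\frac12(11,5,3,1)$, the highest root is $\beta=e_1+e_2$, and the highest short root is $e_1$. For a real weight $\nu$, let $e^\nu$ be the corresponding positive character, so that $e^\beta=|\beta|$. Induction and Jacquet functors are normalized.

Let $M_0\subset M_1\subset M$ be the Levi subgroups with simple roots $\{\alpha_3\}$, $\{\alpha_2,\alpha_3\}$ and $\{\alpha_2,\alpha_3,\alpha_4\}$. Their adjoint groups are $\PGL_2$, $\PGSp_4$ and $\PGSp_6$, and we inflate representations accordingly. The standard parabolic $P=MN$ is the Heisenberg parabolic. We have $M\simeq\GSp_6$, with similitude $\beta$ and centre $\beta^\vee(\mathbb G_m)$. The roots of $M$ are $\pm2f_i$ and $\pm f_i\pm f_j$, where
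\[
f_1=\tfrac12(e_1-e_2),\qquad f_2=\tfrac12(e_3+e_4),\qquad f_3=\tfrac12(e_3-e_4).
\]
The group $M_1$ is the Levi of the Klingen parabolic of $M$.

For a short root $\gamma$, the roots orthogonal to $\gamma$ form a system of type $B_3$. Let $L_\gamma$ be the corresponding Levi subgroup and $\rho_\gamma$ the half sum of its positive roots. Then $|\rho_\gamma|^2=35/4$.

\subsection{The Satake parameters}

Let $w$ be a finite place at which $\pi$ is unramified. Then $\pi_w$ is induced from an unramified character $\chi_w$. Its value $t_w$ at a uniformizer satisfies $q_w^{-1/2}<|t_w|<q_w^{1/2}$. The parameter $c_w$ is the $W$-orbit of
\begin{equation}\label{eq:cw}
(\chi_w\circ\gamma)\,e^{\rho_\gamma},
\end{equation}
for any short root $\gamma$.

Call $w$ \emph{good} if $\chi_w$ is unitary and $\chi_w^2\neq1$. The number $t_w+t_w^{-1}$ is real, and its square has mean value one by Rankin--Selberg theory. Hence there are infinitely many good places. The difference of two distinct short roots is primitive in the root lattice unless the roots are opposite. At a good place, therefore, the stabilizer of $\chi_w\circ\gamma$ in $W$ is the stabilizer of $\gamma$, and the character \eqref{eq:cw} has trivial stabilizer.

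\subsection{The packets}

Let $\kappa_v^+$ be the Langlands quotient of $\Ind_{M_0}^{M_1}(\pi_ve^{e_3/2})$, a representation of $\PGSp_4(k_v)$. If $\pi_v$ is square-integrable, let $\pi_v'$ be its Jacquet--Langlands transfer to the quaternion division algebra $D_v$. Let $\kappa_v^-$ be the theta lift of $\pi'_v\boxtimes\mathbf1$ from $\GSO(D_v)$ to $\PGSp_4(k_v)$. We need the following facts about Saito--Kurokawa representations \cite{PS,Sch,Gan}.
\begin{enumerate}
\item[(SK)] The representation $\kappa_v^-$ is irreducible and tempered. For real $v$, it has the same infinitesimal character as $\kappa_v^+$. If a cuspidal representation of $\PGSp_4(\A)$ is nearly equivalent to $\bigotimes\kappa_v^+$, then each of its local components is $\kappa_v^+$ or $\kappa_v^-$.
\end{enumerate}

Put
\[
\lambda^+=(\tfrac52,\tfrac32,\tfrac12,0)=2\beta+f_1+\tfrac12e_3,\qquad
\lambda^-=(\tfrac52,\tfrac32,0,0)=2\beta+f_1.
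\]
Define $\tau_v^\pm$ to be the Langlands quotient of $\Ind_{M_1}^M(\kappa_v^\pm e^{f_1})$, a representation of $\PGSp_6(k_v)$. Define $\sigma_v^+$ and $\sigma_v^-$ to be the Langlands quotients of
\[
\Ind_{M_0}^{G^*}(\pi_ve^{\lambda^+})\qquad\text{and}\qquad\Ind_{M_1}^{G^*}(\kappa_v^-e^{\lambda^-}).
\]
These are standard modules. Indeed, if $\pi_v$ has exponent $t\in[0,\frac12)$, the simple coroots take the values $1,\frac12-t,2t,\frac12-t$ on $\lambda^++te_4$. On $\lambda^-$ they take the values $\frac32,0,0,1$. In particular $\sigma_v^+\not\simeq\sigma_v^-$ and $\tau_v^+\not\simeq\tau_v^-$. At an unramified place, $\sigma_w^+$ is spherical with parameter $c_w$.

\begin{lemma}\label{lem:standard}
The representation $\sigma_v^\pm$ is the unique irreducible quotient of $\Ind_P^{G^*}(\tau_v^\pm e^{2\beta})$ and the unique irreducible submodule of $\Ind_P^{G^*}(\tau_v^\pm e^{-2\beta})$. The representation $\tau_v^\pm$ is the unique irreducible submodule of $\Ind_{M_1}^M(\kappa_v^\pm e^{-f_1})$. Every root in $N$ has positive inner product with every $W_M$-conjugate of the Langlands exponent of $\sigma_v^\pm$.
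\end{lemma}

\begin{proof}
The first induced module is a quotient of the standard module. The longest Weyl element is $-1$ and induces inner automorphisms of $\PGL_2$ and $\PGSp_4$. Thus the other two modules embed in co-standard modules. The last assertion holds because the exponent is dominant, is strictly positive on $\alpha_1$, and $W_M$ permutes the roots in $N$.
\end{proof}

For $\eps\in\cE$ put $\tau^\eps=\bigotimes\tau_v^{\eps_v}$ and $\sigma^\eps=\bigotimes\sigma_v^{\eps_v}$.

\section{The class on \texorpdfstring{$\PGSp_6$}{PGSp6}}\label{sec:sp6}

For an unramified place $w$ and a short root $\gamma$ of $M$, put
\[
J_w=\Ind_{M\cap L_\gamma}^M(\chi_w\circ\gamma).
\]
Its standard and spin Satake parameters have eigenvalues
\begin{equation}\label{eq:satake}
\{1,\ q_w^{\pm1},\ t_w^{\pm1}q_w^{\pm1/2}\}\qquad\text{and}\qquad
\{1,\ 1,\ q_w^{\pm1},\ t_w^{\pm1}q_w^{\pm1/2}\}.
\end{equation}
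Say that an invariant space of automorphic forms on $\PGSp_6$ has \emph{type $\pi$} if, for almost all $w$, all its irreducible $M(k_w)$-subquotients are subquotients of $J_w$. Let $\cV$ be the sum of all spaces of type $\pi$.

\begin{theorem}\label{thm:sp6}
The forms in $\cV$ are square-integrable, and $\cV\simeq\bigoplus_{\eps\in\cE}\tau^\eps$.
\end{theorem}

\subsection{The cuspidal exponents}

There are two parabolic subgroups of $M$ with Levi $M_0$ for which $f_1$ and $e_3$ are positive. Denote them by $P'$ and $P''$. Their general linear blocks are $(\GL_1,\GL_2)$ and $(\GL_2,\GL_1)$, in these orders, and they lie in a common Siegel parabolic.

\begin{lemma}\label{lem:exponents}
Every cuspidal component of a form in $\cV$ is of one of the following types.
\begin{enumerate}
\item[(a)] A cuspidal representation of $\PGSp_6$.
\item[(b)] $\kappa e^{-f_1}$ along the Klingen parabolic, where $\kappa$ is cuspidal on $\PGSp_4$ and nearly equivalent to $\bigotimes\kappa_v^+$.
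\item[(c)] $\pi e^{-f_1-e_3/2}$ along $P'$ or $P''$.
\end{enumerate}
The forms in $\cV$ are square-integrable, and their constant terms have no logarithmic terms.
\end{lemma}

\begin{proof}
Let $\xi$ be a general linear block of a cuspidal component, and let $x$ be its real exponent. For almost all $w$, the Satake eigenvalues of $\xi_w$ form a subset of $\{q_w^{\pm1},t_w^{\pm1}q_w^{\pm1/2}\}$.

A twist of $\xi_w$ is generic and unitary. Thus the exponents of $\xi_w$ differ from $x$ by less than $\frac12$. Those not equal to $x$ come in pairs, symmetric about $x$, whose eigenvalues have the same argument. At a good place, two available eigenvalues with the same argument have exponents differing by $1$ or $2$. Hence all exponents equal $x$ there. So either $|x|=1$ and $\xi$ is a character, or $|x|=\frac12$ and $\xi$ has rank at most two.

Now use all unramified places. If $|x|=1$, then $\xi=|\cdot|^{\pm1}$. A character with $|x|=\frac12$ would make $\pi$ nearly equivalent to a sum of two Hecke characters, contrary to the theorem of Jacquet and Shalika. In rank two, strong multiplicity one gives $\xi=\pi|\det|^{\pm1/2}$. In that case the block $|\cdot|^{\pm1}$ must occur as well. Otherwise we would have a cuspidal representation of $\GL_2$ with adjoint parameter $\{q_w,1,q_w^{-1}\}$.

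The signs are determined at a good place. By the geometric lemma, the twelve exponents of $J_w$ are $(\chi_w\circ\gamma)e^{-\rho'_\gamma}$. Here $\gamma$ runs over the short roots of $M$, and $\rho'_\gamma$ is the half sum of the positive roots of $M$ orthogonal to $\gamma$. In the basis $f_i$, the coordinate of $-\rho'_\gamma$ of absolute value one is $-1$, and the earlier of the other two is $-\frac12$. Thus the blocks are $|\cdot|^{-1}$ and $\pi|\det|^{-1/2}$.

The spin parameter in \eqref{eq:satake} determines the remaining factor. In case (b), it is the spin parameter of $\kappa_w$ tensored with $\{q_w^{\pm1/2}\}$, which determines $\kappa_w$. In case (c), the only ambiguity is a quadratic twist. This is excluded because $-q_w$ is not a spin eigenvalue.

All the listed exponents lie in the open negative cone, so the forms are square-integrable \cite[I.4.11]{MW}. In particular $\cV$ is semisimple. At a good place the exponents of $J_w$ are distinct. Hence the centre of a Levi subgroup acts semisimply on the Jacquet modules of the constituents of $J_w$. This excludes logarithmic terms.
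\end{proof}

Accordingly, write $\cV=\cV_a\oplus\cV_b\oplus\cV_c$ for the decomposition by cuspidal support.

\subsection{Theta lifts from quaternion algebras}

The set $\cE$ is in bijection with the quaternion algebras $D$ over $k$ for which the Jacquet--Langlands transfer $\pi^D$ exists. Let $V$ be $D$ with its norm form. Then $\GSO(V)$ modulo its centre is $PD^\times\times PD^\times$. Let $\theta_n(D)$ be the theta lift of $\pi^D\boxtimes\mathbf1$ to $\PGSp_{2n}$, defined by integration over $\SO(V)(k)\backslash\SO(V)(\A)$. We use the similitude correspondence of \cite{Rob,GT}. Its local big theta lifts have at most one irreducible quotient, and they are irreducible or zero when $D_v$ is a division algebra.

If $D$ is split we need only $n=3$, and the integral must be regularized. The second factor $\SL_2\subset\SO(V)$ is paired with a split orthogonal group in twelve variables. In the Schr\"odinger model for this pair, all terms of the theta series decrease rapidly in the $\SL_2$-variable, except the term at the origin. That term lies in the principal series $\Ind(|\cdot|^5)$. Choose a finite place, and an element $z$ of the Bernstein centre of $\SL_2$ there, supported on the unramified component, which kills this principal series and is $1$ on the trivial representation. Apply $z$ to the Schwartz function, integrate over $\SL_2$, and then integrate against $\pi$ over the quotient $\PGL_2$. Since $z$ is central, the result has the same equivariance as the usual lift.

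\begin{proposition}\label{prop:theta}
\leavevmode
\begin{enumerate}
\item The space $\theta_3(D)$ is a nonzero irreducible subspace of $\cV$. Its component at a place where $D$ ramifies is $\tau_v^-$. At the other places its component is a representation $\theta_v$ independent of $D$.
\item It has a nonzero Siegel Fourier coefficient at a nondegenerate isotropic ternary form if and only if $D$ is split.
\item If $D$ is a division algebra, then $\theta_2(D)$ is zero or irreducible cuspidal, and $\theta_3(D)\subset\cV_a\oplus\cV_b$. The Klingen constant terms of $\theta_3(D)$ span $\theta_2(D)e^{-f_1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $x\in V^3$ be a basis of the trace zero elements. The group $\SO(V)(k)$ acts simply transitively on triples with the same Gram matrix as $x$. The corresponding Fourier coefficient therefore unfolds to
\[
\int_{\SO(V)(\A)}\phi(h^{-1}x)F(h)\,dh,\qquad F\in\pi^D\boxtimes\mathbf1.
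\]
In the split case $z$ drops out, since $F$ is $\SL_2$-invariant. The orbit of $x$ is closed, so the integral is nonzero for some Schwartz function $\phi$. Only forms represented by a multiple of $V$ can occur in the Fourier expansion. This proves nonvanishing and (2).

At an unramified place, $\pi_w\boxtimes\mathbf1$ is induced from the character $\chi_w\circ\det$ of the stabilizer of an isotropic plane, with trivial central character. Apply Kudla's filtration to this parabolic \cite{GT}. Its boundary terms have exponents of absolute value at least $2$, so they do not contribute. Thus the big theta lift is a quotient of the open term, which has the constituents of $J_w$. Hence $\theta_3(D)\subset\cV$. It is therefore semisimple, and local Howe duality makes it irreducible.

At a ramified place, restriction of Schwartz functions from $V^3$ to $V^2$ gives a nonzero map from the irreducible local lift to $\Ind_{M_1}^M(\kappa_v^-e^{-f_1})$. By Lemma~\ref{lem:standard}, the lift is $\tau_v^-$. This proves (1).

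The lifts $\theta_0(D)$ and $\theta_1(D)$ vanish, since $\pi^D$ is infinite dimensional. Part (3) is then Rallis' formula for the constant terms of a theta lift.
\end{proof}

\subsection{Exhaustion}

Let $\varrho$ be an irreducible cuspidal representation of $\Sp_{2n}(\A)$, with $n=2$ or $3$. We use two results.
\begin{enumerate}
\item[(KR)] If $L^S(s,\varrho,\Std)$ has a pole at $s=n-1$, then $\varrho$ has a nonzero theta lift to $\mathrm O(V)$ for some four-dimensional $V$ of trivial discriminant \cite{KR,Yam}.
\item[(M)] If $V$ is the first occurrence of $\varrho$ in its Witt tower, then the theta lift back to $\Sp_{2n}$ of the lift of $\varrho$ is $\varrho$ \cite{Moe}.
\end{enumerate}

\begin{lemma}\label{lem:cusp}
The space $\cV_a$ is spanned by the cuspidal $\theta_3(D)$, with $D$ a division algebra. If $L^S(s,\bigotimes\kappa_v^+,\Std)$ has a pole at $s=1$, then the cusp forms nearly equivalent to $\bigotimes\kappa_v^+$ are spanned by the $\theta_2(D)$, with $D$ a division algebra.
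\end{lemma}

\begin{proof}
By \eqref{eq:satake}, the standard $L$-function of a constituent of $\cV_a$ is
\[
L^S(s+\tfrac12,\pi)L^S(s-\tfrac12,\pi)\zeta^S(s+1)\zeta^S(s)\zeta^S(s-1),
\]
which has a pole at $s=2$. So (KR) applies in both cases.

Suppose that an irreducible cuspidal $\varrho$ in the class is orthogonal to all the cuspidal $\theta_n(D)$. By (KR), it has a nonzero lift to $\mathrm{GO}(V)$, where $V$ is a quaternion algebra $D$. It does not lift to $\mathrm O(1,1)$, since $q_w^{n-1}$ is not a standard Satake eigenvalue. Thus $V$ is a first occurrence. The lift is a sum of representations $\varrho_1\boxtimes\varrho_2$ of $PD^\times\times PD^\times$, which are cuspidal if $D$ is split.

The unramified correspondence shows that $\varrho_{1,w}\otimes\varrho_{2,w}$ has eigenvalues $t_w^{\pm1}q_w^{\pm1/2}$. Hence one of the $\varrho_{i,w}$ is one dimensional, and so that $\varrho_i$ is a quadratic character $\eta$. Therefore $D$ is a division algebra, and the other factor is $\pi^D\otimes\eta$.

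Let $\varrho'$ be the lift back to $\PGSp_{2n}$ of the lift of $\varrho$. It is contained in $\sum_\eta\theta_n(D)\otimes\eta$. It is cuspidal by (M), and it is not orthogonal to $\varrho$, by adjunction. The summands with $\eta\neq1$ are not nearly equivalent to $\varrho$, by their spin parameters. Hence $\varrho'$ contains the irreducible space $\theta_n(D)$. This space is then cuspidal and not orthogonal to $\varrho$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sp6}]
We first show that
\begin{equation}\label{eq:ab}
\cV_a\oplus\cV_b=\sum_{D\text{ division}}\theta_3(D).
\end{equation}
By Lemma~\ref{lem:cusp}, we may assume that $\cV_b\neq0$. Then, for some $\kappa$ as in Lemma~\ref{lem:exponents}(b), the Klingen intertwining operator on $\kappa e^{sf_1}$ has a pole at $s=1$ \cite[IV.3.11]{MW}. By (SK), the local Langlands exponents of $\kappa$ are less than one, so the local integrals converge there. Hence $L^S(s,\kappa,\Std)$ has a pole at $s=1$.

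By Lemma~\ref{lem:cusp}, the Klingen constant term embeds $\cV_b$ in a sum of modules $\Ind_{M_1}^M(\theta_2(D)e^{-f_1})$. Each nonzero one has irreducible socle, by (SK) and Lemma~\ref{lem:standard}. That socle is the image of $\theta_3(D)$, by Proposition~\ref{prop:theta}(3). Since $\cV_b$ is semisimple, \eqref{eq:ab} follows.

Next consider $\cV_c$. Suppose that the constant term along $P''$ vanishes on a subrepresentation. Its Siegel constant terms are then automorphic forms on $\GL_3$ whose only cuspidal exponent is $(-1,-\frac12,-\frac12)$. They are square-integrable modulo the centre. But $\GL_3$ has no residual spectrum supported on $\GL_1\times\GL_2$. So all cuspidal components vanish, and the subrepresentation is zero. Thus $\cV_c$ embeds in $\Ind_{P''}^M(\pi e^{-f_1-e_3/2})$.

The representation $\pi_v|\det|^{-1/2}\times|\cdot|^{-1}$ of $\GL_3(k_v)$ is irreducible, because $L(s,\pi_v)$ is holomorphic for $\operatorname{Re}s\geq\frac12$. We may therefore replace $P''$ by $P'$ at every place. The resulting local modules are co-standard, with socle $\tau_v^+$. Hence $\cV_c$ is zero or isomorphic to $\bigotimes\tau_v^+$.

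Finally, let $D$ be split. By Proposition~\ref{prop:theta}(2), the space $\theta_3(D)$ is not contained in \eqref{eq:ab}. It therefore projects isomorphically onto $\cV_c$. This shows that $\cV_c\neq0$ and that $\theta_v\simeq\tau_v^+$ for every $v$. So $\cV$ is a sum of irreducible subspaces isomorphic to $\tau^\eps$, one for each $\eps\in\cE$. They are inequivalent, and the sum is direct.
\end{proof}

\section{The split group}\label{sec:split}

\begin{theorem}\label{thm:split}
We have $\cA_\pi(G^*)\simeq\bigoplus_{\eps\in\cE}\sigma^\eps$.
\end{theorem}

\subsection{The constant term}

We need the following theorem of Gomez, Gourevitch and Sahi \cite[Section~8]{GGS}. Let $\sigma$ be an automorphic representation. Among the rational nilpotent elements whose neutral Fourier coefficient is nonzero on $\sigma$, let $X$ have an orbit of maximal dimension. Then the degenerate Fourier coefficient attached to any Whittaker pair $(S,X)$ is nonzero on $\sigma$.

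\begin{lemma}\label{lem:injective}
The constant term along $P$ is injective on $\cA_\pi(G^*)$.
\end{lemma}

\begin{proof}
It suffices to show that it is nonzero on each irreducible $\sigma\subset\cA_\pi(G^*)$. For almost all $w$, the representation $\sigma_w$ is a subquotient of the degenerate principal series
\begin{equation}\label{eq:dps}
\Ind_{L_{e_1}}^{G^*}(\chi_w\circ e_1).
\end{equation}
By \cite{MW87}, the element $X$ above lies in the closure of the Richardson orbit $\widetilde A_2$. The nonzero orbits in this closure have weighted diagrams
\[
(1,0,0,0),\qquad(0,1,0,0),\qquad(0,0,0,1),\qquad(0,0,0,2).
\]
After rational conjugation, the neutral element is dominant and $X$ is generic in $\mathfrak g(2)$.

We claim that a rational conjugate of $X$ is centralized by the coroot of a long root. In the first two cases, $\alpha_2^\vee$ and $\alpha_1^\vee$, respectively, centralize all of $\mathfrak g(2)$. In the last two cases, $\mathfrak g(2)$ is the vector or the spin representation of the split $\Spin_7$, and $X$ has nonzero norm. The group $\Spin_7(k)$ is transitive on vectors of a given nonzero norm, by Witt's theorem and \cite{Igu}. So we may move $X$ into the hyperbolic plane spanned by the roots $e_1\pm e_2$, respectively $\frac12(e_1\pm(e_2+e_3+e_4))$. These planes are centralized by $(e_3+e_4)^\vee$ and $(e_2-e_3)^\vee$. This proves the claim.

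All long roots are conjugate to $\beta$. We may thus assume that $X$ and its neutral element $h$ lie in the Lie algebra of $M$. For large $m$, the unipotent group attached to the Whittaker pair $(h+m\beta^\vee,X)$ contains $N$, and its character is trivial on $N$. This nonzero Fourier coefficient factors through the constant term.
\end{proof}

\begin{proposition}\label{prop:upper}
The constant term embeds $\cA_\pi(G^*)$ in $\Ind_P^{G^*}(\cV e^{-2\beta})$. Consequently $\cA_\pi(G^*)$ embeds in $\bigoplus_{\eps\in\cE}\sigma^\eps$.
\end{proposition}

\begin{proof}
The exponents of \eqref{eq:dps} are $(\chi_w\circ\gamma)e^{-\rho_\gamma}$, as $\gamma$ runs over the short roots. The group $W_M$ has three orbits on these roots, given by $\langle\gamma,\beta^\vee\rangle=1,0,-1$. By the geometric lemma, the Jacquet module of \eqref{eq:dps} along $P$ has three corresponding pieces. The middle one is $J_we^{-2\beta}$. The centre $\beta^\vee(\mathbb G_m)$ acts on the pieces by
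\[
\chi_w|\cdot|^{-5/2},\qquad|\cdot|^{-4},\qquad\chi_w^{-1}|\cdot|^{-5/2}.
\]

Let $\eta$ be a Hecke character occurring as a central exponent of the constant term. For almost all $w$, the character $\eta_w$ is one of these three. The real exponent of $\eta$ does not depend on $w$, and the outer two have real exponents in $(-3,-2)$. So either $\eta=|\cdot|^{-4}$, or $\eta_w=\chi_w^{\pm1}|\cdot|^{-5/2}$ for almost all $w$. The second possibility contradicts the cuspidality of $\pi$.

Thus only the middle piece contributes. The centre acts on it by scalars, so there are no logarithmic terms. After twisting by $e^{2\beta}$, the constant terms span a space of type $\pi$. Lemma~\ref{lem:injective} gives the first assertion. The second follows from Theorem~\ref{thm:sp6} and Lemma~\ref{lem:standard}, since $\cA_\pi(G^*)$ is semisimple.
\end{proof}

\subsection{The residues}

Fix $\eps\in\cE$ and realize $\tau=\tau^\eps$ in $\cV$. Let $E(s,\phi)$ be the Eisenstein series on $\Ind_P^{G^*}(\tau e^{s\beta})$.

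\begin{proposition}\label{prop:lower}
The series $E(s,\phi)$ has a simple pole at $s=2$. Its residues are square-integrable and span a copy of $\sigma^\eps$.
\end{proposition}

\begin{proof}
Let $\mu$ be the real exponent of a cuspidal component of $\tau$. In the three cases of Lemma~\ref{lem:exponents}, the Levi subgroup is $M$, $M_1$ or $M_0$, and $\mu+2\beta$ is
\[
(2,2,0,0),\qquad(\tfrac32,\tfrac52,0,0),\qquad(\tfrac32,\tfrac52,-\tfrac12,0).
\]
The cuspidal components of $E(s,\phi)$ are obtained from those of $\phi$ by intertwining operators which invert some of the restricted roots in $N$, and none in $M$ \cite{BL}. Each such operator is a product of rank-one operators.

By the last assertion of Lemma~\ref{lem:standard}, all the local integrals converge near $s=2$. The poles of the rank-one operators therefore come from the partial $L$-functions in the numerators of the Gindikin--Karpelevich formula. These are listed below, with their arguments at $s=2$.
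\[
\begin{array}{c|c|c|c}
\text{case}&\text{roots in }N&\text{numerator}&x\\ \hline
\text{(a)}&\beta&L(x,\tau,\Spin)L(2x,\tau,\Std)&2\\ \hline
\text{(b)}&e_1,\ e_2&L(x,\pi)\zeta(x+\frac12)\zeta(x-\frac12)\zeta(2x)&\frac32,\ \frac52\\
&\beta&L(x+\frac12,\pi)L(x-\frac12,\pi)\zeta(x)&4\\ \hline
\text{(c)}&e_1,\ e_2&L(x,\pi)\zeta(2x)&\frac32,\ \frac52\\
&e_1\pm e_3,\ e_2\pm e_3,\ \beta&\zeta(x)&1,2,2,3,4\\
&\frac12(\beta\pm e_3)&L(x,\pi)&\frac72,\ \frac92
\end{array}
\]
In each case exactly one root gives a pole, and the pole is simple. That root is $\beta$, $e_1$, or $e_1+e_3$, respectively. Hence $E(s,\phi)$ has at most a simple pole at $s=2$.

A term with a pole is a component along a parabolic for which the singular root is negative. The vectors $f_1$ in case (b), and $f_1,e_3$ in case (c), remain positive for this parabolic. Now
\[
\mu+2\beta=2\beta,\qquad 4e_1-5f_1,\qquad 4(e_1+e_3)-5f_1-\tfrac92e_3
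\]
in the three cases. Each is a strictly negative combination of a basis consisting of positive multiples of positive roots. Thus every cuspidal exponent of the residue lies in the open negative cone, and the residue is square-integrable.

It remains to see that the residue is nonzero. The long intertwining operator for $P$ is a product of convergent local integrals, which are nonzero, and of
\[
\frac{L^S(s,\tau,\Spin)L^S(2s,\tau,\Std)}{L^S(s+1,\tau,\Spin)L^S(2s+1,\tau,\Std)}.
\]
By \eqref{eq:satake}, this ratio has a pole at $s=2$, coming from $\zeta^S(s-1)$. The vector $\mu+2\beta$ is orthogonal to no restricted root. So different terms of the constant term have different exponents at $s=2$, and the pole cannot cancel.

The residues form a nonzero semisimple quotient of $\Ind_P^{G^*}(\tau e^{2\beta})$. By Lemma~\ref{lem:standard}, this quotient is $\sigma^\eps$.
\end{proof}

Propositions~\ref{prop:upper} and \ref{prop:lower} prove Theorem~\ref{thm:split}.

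\section{The real members of the packets}\label{sec:real}

In this section $T$ is a compact maximal torus, and $\lambda$ is a dominant regular integral weight. An element $\delta\in T[2]$ is a homomorphism from the root lattice to $\{\pm1\}$. Let $G_\delta$ be the real form with Cartan involution $\operatorname{Ad}\delta$. Let $D_\delta$ be its discrete series with Harish-Chandra parameter $\lambda$, and let $f_\delta$ be a pseudo-coefficient of $D_\delta$. Every discrete series of every real form with infinitesimal character $\lambda$ is $D_\delta$ for exactly one $\delta$.

Since $e_1+e_2+e_3+e_4$ is twice a root, we have $\delta(e_1)=\delta(e_2)\delta(e_3)\delta(e_4)$. Let $r$ be the number of factors on the right that equal $-1$. Counting noncompact roots gives the following table.
\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c}
r&\delta(e_1)&\text{real form of the $B_3$ in }L_{e_1}&G_\delta\\ \hline
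0&+&\mathfrak{so}(7)&\text{compact or of rank one}\\
1&-&\mathfrak{so}(5,2)&\text{split}\\
2&+&\mathfrak{so}(4,3)&\text{split}\\
3&-&\mathfrak{so}(6,1)&\text{of rank one}
\end{array}
\end{equation}

An irreducible unitary representation of $G_\delta$ with infinitesimal character $\lambda$ is a module $A_{\mathfrak q}$, by Salamanca-Riba \cite{SR}. For a suitable choice of $\delta$, the Levi $L$ of $\mathfrak q$ is standard for the chamber of $\lambda$. The Langlands exponent of $A_{\mathfrak q}$ is the half sum of the positive restricted roots of $L$ \cite[Theorem~6.16]{VZ}. Let $q(L)$ be half the dimension of the symmetric space of $L$. The resolution of $A_{\mathfrak q}$ by standard modules \cite{AJ} gives
\begin{equation}\label{eq:index}
\tr A_{\mathfrak q}(f_{\delta'})=
\begin{cases}(-1)^{q(L)}&\text{if }\delta'\in W_L\delta,\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{proposition}\label{prop:real}
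Let $v$ be real. The infinitesimal character of $\sigma_v^\pm$ is regular and integral if and only if $\pi_v$ is a discrete series of weight $2n+12$, with $n\geq0$. It is then $\lambda=\rho+ne_1$. In that case there are $\delta^+,\delta^-\in T[2]$, defining the split form, such that
\[
\delta^\pm(e_1)=\pm1,\qquad\tr\sigma_v^\pm(f_{\delta^\pm})=\pm1,\qquad\tr\sigma_v^\pm(f_{\delta^\mp})=0.
\]
\end{proposition}

\begin{proof}
The infinitesimal character is $(\frac52,\frac32,\frac12,y)$, where $y=(m-1)/2$ for the discrete series of weight $m$. It is regular and integral exactly when $y\in\frac12+\mathbb Z$ and $|y|\geq\frac{11}2$. Since $\pi_v$ is unitary, this gives the first two assertions.

Both $\sigma_v^+$ and $\sigma_v^-$ are unitary. To see this, apply Theorem~\ref{thm:split} over $\Q$ to a newform of the given weight that is square-integrable at some prime. So each is a module $A_{\mathfrak q}$, and $L$ is a proper Levi subgroup. Their Langlands exponents have squared lengths
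\[
|\lambda^+|^2=\tfrac{35}4,\qquad|\lambda^-|^2=\tfrac{17}2.
\]
For a proper Levi not of type $B_3$, the squared length of the half sum of positive roots is at most $7$. Thus $L=L_{e_1}$ in both cases. The restricted half sums for $\mathfrak{so}(4,3)$ and $\mathfrak{so}(5,2)$ have squared lengths $\frac{35}4$ and $\frac{17}2$. By \eqref{eq:table}, the representation $\sigma_v^+$ has $r=2$ and $q(L)=6$, while $\sigma_v^-$ has $r=1$ and $q(L)=5$. The group $W_L$ fixes $e_1$. Now apply \eqref{eq:index}.
\end{proof}

\begin{remark}
The proof identifies $\sigma_v^+$ with the module $A_{\mathfrak q}(ne_1)$ that is the theta lift of $\pi_v$ in \cite[Theorem~1.1(4)]{Sav}. For the $p$-adic theta lifts, compare \cite[Theorem~1.2]{KS}.
\end{remark}

\section{Comparison with the split group}\label{sec:trace}

Now let $G$ be any form of $F_4$, and let $\Sigma$ be the set of places where it is not split. Throughout this section we assume that
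\begin{equation}\label{eq:hyp}
|\Sigma|\geq2,\qquad\text{or}\qquad k=\Q\text{ and }\Sigma=\{\infty\}.
\end{equation}
We identify $G(k_v)$ with $G^*(k_v)$ for $v\notin\Sigma$. A superscript $\Sigma$ denotes the product over these places. Write $m_G(\sigma)$ for the multiplicity of $\sigma$ in the discrete spectrum.

For each $v\in\Sigma$, fix a dominant regular integral weight $\lambda_v$ and elements $\delta_v,\delta_v^*\in T[2]$. We require that $\delta_v$ define $G(k_v)$, that $\delta_v^*$ define the split form, and that
\begin{equation}\label{eq:match}
\delta_v(e_1)=\delta_v^*(e_1).
\end{equation}

\begin{theorem}[Comparison]\label{thm:compare}
Let $\sigma^\Sigma$ be an irreducible unitary representation with Satake parameter $c_w$ at almost all $w$. Then
\[
\sum_{\sigma_\Sigma}m_G(\sigma_\Sigma\otimes\sigma^\Sigma)\prod_{v\in\Sigma}\tr\sigma_v(f_{\delta_v})
=\sum_{\sigma_\Sigma}m_{G^*}(\sigma_\Sigma\otimes\sigma^\Sigma)\prod_{v\in\Sigma}\tr\sigma_v(f_{\delta_v^*}).
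\]
\end{theorem}

\subsection{The elliptic terms}

Let $H$ be a connected reductive group over $k$. If $k\neq\Q$, we take $H$ to be semisimple. If $k=\Q$, we work modulo $A_H(\R)^\circ$, where $A_H$ is the split centre. For a test function $h=\bigotimes h_v$, let $R^H(h)$ be its trace on the discrete spectrum. Let $T^H(h)$ be the sum of the strongly regular elliptic terms of the trace formula.

Call $h$ \emph{simple} if it satisfies three conditions. Its archimedean components are $K$-finite. For each $v\in\Sigma$, the function $h_v$ is a linear combination of pseudo-coefficients of discrete series. For some finite place $u$, the function $h_u$ is supported on strongly regular elements.

All measures below live on a compact set of Hermitian Satake parameters. On such a set, the Satake transforms are dense in the continuous functions.

\begin{lemma}\label{lem:simple}
Let $h$ be simple.
\begin{enumerate}
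\item If $|\Sigma|\geq2$, then $T^H(h)=R^H(h)$.
\item Let $k=\Q$, and let $w\neq u$ be a prime at which $H$ is split. As a functional of the spherical function $h_w$, the difference $R^H(h)-T^H(h)$ is given by a finite measure without atoms.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $h$ is cuspidal at one place, the spectral side of the invariant trace formula reduces to its discrete part \cite[Theorem~7.1]{Ar88}. The terms of the discrete part attached to proper Levi subgroups have singular infinitesimal characters at $\Sigma$, so they vanish. Thus the spectral side is $R^H(h)$. If $h$ is cuspidal at two places, the geometric side involves only orbital integrals, by the same theorem. The condition at $u$ then leaves $T^H(h)$. This proves (1).

We prove (2) by induction on the semisimple rank. We may assume that $h_\infty$ is a pseudo-coefficient of one discrete series, with character $\Theta$. By \cite[Sections~3--4]{Ar89} and \cite[Theorem~5.1]{Ar93}, the difference $R^H(h)-T^H(h)$ is a linear combination, over proper Levi subgroups $L$, of the sums
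\begin{equation}\label{eq:parabolic}
\sum_{x}\operatorname{vol}(x)\,\Phi_L(x)\,O_x(h_L^\infty).
\end{equation}
Here $x$ runs over the strongly regular elliptic classes of $L(\Q)$, the factor $\operatorname{vol}(x)$ is the volume occurring in $T^L$, and $h_L^\infty$ is the constant term of the finite part of $h$. The function $\Phi_L$ vanishes unless $x$ is elliptic in $L(\R)$. On elliptic elements it is a constant multiple of $|D^H(x)/D^L(x)|^{1/2}\Theta(x^{-1})$.

Write $x=ax^1$ at infinity, with $a\in A_L(\R)^\circ$. We use Harish-Chandra's formulas for discrete series characters. For fixed $a$, they show that $\Phi_L$ times the Weyl denominator of $L$ is a finite sum of regular exponentials on each component of the compact torus. The exponents belong to a fixed finite set, and $\Phi_L$ is invariant under the real Weyl group of $L$. Hence
\[
\Phi_L(ax^1)=\sum_j\varphi_j(a)\,O_{x^1}(h_j),
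\]
for finitely many pseudo-coefficients $h_j$ of discrete series of $L(\R)/A_L(\R)^\circ$. The same formulas show that each $\varphi_j$ decays exponentially on $\mathfrak a_L/\mathfrak a_H$.

Split the component of $h_L^\infty$ away from $w$ into finitely many pieces, on each of which the rational characters of $L$ have constant absolute value. Fix one piece. By the product formula, $\log a=Y_0+Y(x_w)$, where $Y_0$ is fixed and $Y$ is a homomorphism from $L(\Q_w)$ onto a lattice $\Lambda\subset\mathfrak a_L/\mathfrak a_H$. The function $\varphi_j$ is summable on $Y_0+\Lambda$. It is therefore the Fourier transform of a continuous function on the dual torus $\Lambda^*$.

It follows that \eqref{eq:parabolic} is a finite sum of integrals over $\omega\in\Lambda^*$, against continuous densities, of the distributions $T^L$ evaluated on simple functions with $w$-component $\omega\cdot h_{w,L}$. By induction, $T^L$ is given by a finite measure in the $w$-variable. The torus $\Lambda^*$ has positive dimension and acts on Satake parameters with finite stabilizers. Averaging over it therefore removes all atoms. Finally, the map from Satake parameters of $L$ to those of $H$ is finite-to-one.
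\end{proof}

\subsection{The stable terms}

We use the stabilization of the strongly regular elliptic terms \cite{Lan83,Kot}, together with transfer and the fundamental lemma \cite{She,Wal,Hal,Ngo}. For a pure inner form $G'$ of a split group, and a function $f$ with strongly regular support at some place, it reads
\begin{equation}\label{eq:stab}
T^{G'}(f)=\sum_H\iota(H)\,ST^H(f^H).
\end{equation}
The sum is over elliptic endoscopic data, and the constants $\iota(H)$ do not depend on the inner form. We normalize the transfer factors by a global Whittaker datum and the pure inner twist. They then satisfy the product formula \cite{Kal}.

At a real place we use Shelstad's character identities, in the form given in \cite{Kal}. For a discrete parameter $\varphi$ of $H(\R)$, let $h_\varphi$ be a linear combination of pseudo-coefficients whose stable trace is $1$ on $\varphi$ and $0$ on the other tempered parameters. Let $D$ be a discrete series of $G'(\R)$. Its pseudo-coefficient transfers to
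\begin{equation}\label{eq:shelstad}
e(G')\sum_\varphi\langle D,s_\varphi\rangle\,h_\varphi.
\end{equation}
Here $\varphi$ runs over the parameters of $H$ lifting that of $D$, the element $s_\varphi\in\widehat T[2]$ is the image of the endoscopic element, and $e(G')$ is Kottwitz's sign. As $D$ runs over the packet for all pure inner forms, $\langle D,\cdot\rangle$ runs once over the characters of $\widehat T[2]$.

For $F_4$, all the signs $e(G_\delta)$ equal $1$, since the symmetric spaces have dimensions $28$, $16$ and $0$. The group $\widehat T[2]$ is the root lattice modulo $2$. Since $G_\delta$ is the twist of the compact form by $\delta\in H^1(\R,T)$, we have
\begin{equation}\label{eq:pairing}
\langle D_\delta,s\rangle=\langle D_1,s\rangle\,\delta(s).
\end{equation}

An endoscopic group receiving a nonzero transfer at $\Sigma$ has $s\in\widehat T[2]$. Centralizers in $F_4(\C)$ are connected, so such a group is split. Apart from $G^*$, there are two. If $s$ is the class of a long root, then $H_1$ has type $C_4$, and its long roots are pairwise orthogonal or opposite. If $s$ is the class of a short root $\gamma$, then
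\[
H_2=(\SL_2\times\Spin_7)/\mu_2,
\]
and its roots are $\pm\gamma$ together with the roots of $L_\gamma$.

\begin{lemma}\label{lem:stable}
Let $H=H_1$ or $H_2$. Let $h$ be simple, with $h_v=h_{\varphi_v}$ for $v\in\Sigma$. Then $ST^H(h)$ is a finite sum of terms $T^{H'}(h')$. Here $H'$ is an inner form of $H$, isomorphic to it outside one place $v_1\in\Sigma$. The function $h'$ agrees with $h$ outside $v_1$, and $h'_{v_1}$ is a combination of pseudo-coefficients for the parameter $\varphi_{v_1}$.
\end{lemma}

\begin{proof}
Let $Z$ be the centre of $\widehat H$. Let $z$ run over the classes in $H^1(k_{v_1},H)$ whose associated character of $Z$ is trivial. Each is the localization of a global class that is trivial at all other places \cite[Proposition~2.6]{Kot}. Let $H_z$ be the resulting inner form. At $v_1$, take $e(H_z)\,|\widehat T[2]/Z|^{-1}$ times the sum of the pseudo-coefficients in the packet of $\varphi_{v_1}$.

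Apply \eqref{eq:stab} to each $H_z$, and sum over $z$. The members of these packets correspond to all the characters of $\widehat T[2]/Z$. By \eqref{eq:shelstad} and orthogonality, the transfers to proper endoscopic groups of $H$ cancel. The transfers to $H$ add up to $h_{\varphi_{v_1}}$.
\end{proof}

\subsection{The endoscopic contribution to the class}

The next lemma is the reason that a single sign, namely \eqref{eq:match}, suffices.

\begin{lemma}\label{lem:unitary}
Let $w$ be good, and let $H=H_1$ or $H_2$. Suppose that a unitary spherical representation of $H(k_w)$ has Satake parameter mapping to $c_w$. Then $H=H_2$, and the representation is trivial on $\Spin_7(k_w)$.
\end{lemma}

\begin{proof}
The parameter is $(\chi_w\circ\gamma)e^\nu$, where $\gamma$ is a short root and $\nu$ is the half sum of some positive system of $L_\gamma$. Let $L$ be the Levi subgroup of $H$ whose roots are orthogonal to $\gamma$. We first reduce to $L$, as in \cite{BM}.

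On the coroots outside $L$, the unitary part of the parameter is $\chi_w^{\pm1}$ or $\chi_w^{\pm2}$, which is nontrivial. The corresponding rank-one intertwining operators are invertible. A spherical representation is the image of the long intertwining operator. So our representation is induced from the spherical representation $\varrho$ of $L(k_w)$ with the same parameter.

By unitarity, some Weyl element of $H$ fixes $\chi_w\circ\gamma$ and negates $\nu$. It fixes $\gamma$, so it belongs to $W_L$. Thus $\varrho$ is Hermitian. The induced form on the irreducible unitary representation must be definite, so $\varrho$ is unitary. Its spherical function is bounded. Hence $|\nu|\leq|\rho_L|$, where $\rho_L$ is the half sum of the roots of $L$ that are positive on $\nu$.

On the other hand, $\nu$ is at least $1$ on the positive coroots of $L$. So $\nu-\rho_L$ is dominant for $L$, and
\[
|\nu|^2\geq|\rho_L|^2+|\nu-\rho_L|^2.
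\]
Therefore $\nu=\rho_L$. The simple coroots of $L$ then have height one in $L_\gamma$, and the simple roots of $L$ span a space containing $\nu$. So they are all three simple roots of $L_\gamma$, and $L$ has type $B_3$.

The system $B_3$ contains long roots that are neither orthogonal nor opposite, so $H\neq H_1$. In $H_2$, the group $L$ contains the normal subgroup $\Spin_7$, and $\varrho$ is the character $\chi_w\circ\gamma$.
\end{proof}

\begin{corollary}\label{cor:one}
Let $H'$ be an inner form as in Lemma~\ref{lem:stable}, where each $\varphi_v$ lifts the parameter with infinitesimal character $\lambda_v$. Suppose that a discrete automorphic representation of $H'$ has the infinitesimal character of $\varphi_v$ at every $v\in\Sigma$, and that its Satake parameters map to $c_w$ for almost all $w$. Then $s_{\varphi_v}=e_1$ for every $v\in\Sigma$.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:unitary}, we have $H=H_2$, and the representation is trivial on $\Spin_7(k_w)$ for some $w$. By strong approximation, it is trivial on that factor at all places.

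Let $s_{\varphi_v}$ be the class of the short root $\gamma$. The infinitesimal character on the factor of type $B_3$ is the projection of $\lambda_v$ to $\gamma^\perp$. Thus $|\lambda_v|^2-(\lambda_v,\gamma)^2=35/4$. The projection of $\lambda_v$ to $e_1^\perp$ is regular and integral, so its squared length is at least $35/4$. Hence $|(\lambda_v,\gamma)|\geq(\lambda_v,e_1)$. Since $\lambda_v$ is regular dominant and $e_1$ is the highest short root, $\gamma=\pm e_1$.
\end{proof}

\subsection{Proof of the comparison}

\begin{proof}[Proof of Theorem~\ref{thm:compare}]
Let $d(\sigma^\Sigma)$ be the difference of the two sides. Choose a good place $u$ at which $\sigma_u=\sigma_u^+$. Let $I$ be an Iwahori subgroup at $u$, and let $a\in T(k_u)$ have strictly dominant valuation. Take $f_u$ to be the characteristic function of $IaI$. Every element of $IaI$ is conjugate into $aT(\mathcal O_u)$, so it is strongly regular.

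Let $f^\Sigma$ have this component at $u$, and be $K$-finite at the archimedean places. Put
\[
f=\bigotimes_{v\in\Sigma}f_{\delta_v}\otimes f^\Sigma,\qquad
f^*=\bigotimes_{v\in\Sigma}f_{\delta_v^*}\otimes f^\Sigma.
\]
The transfers of $f_u$ may be chosen with strongly regular support. By \eqref{eq:stab}, \eqref{eq:shelstad} and \eqref{eq:pairing},
\begin{equation}\label{eq:difference}
T^G(f)-T^{G^*}(f^*)=\sum_H\sum_{\varphi=(\varphi_v)}b(H,\varphi)\,
ST^H\Bigl(\bigotimes_{v\in\Sigma}h_{\varphi_v}\otimes(f^\Sigma)^H\Bigr),
\end{equation}
where
\[
b(H,\varphi)=\iota(H)\prod_{v\in\Sigma}\langle D_1,s_{\varphi_v}\rangle\cdot
\Bigl(\prod_{v\in\Sigma}\delta_v(s_{\varphi_v})-\prod_{v\in\Sigma}\delta^*_v(s_{\varphi_v})\Bigr).
\]
This coefficient vanishes for $H=G^*$. By \eqref{eq:match}, it also vanishes if $s_{\varphi_v}=e_1$ for all $v\in\Sigma$.

Use Lemma~\ref{lem:stable} to replace each remaining term $ST^H$ by terms $T^{H'}$. We may then replace every $T$ by the corresponding $R$. If $|\Sigma|\geq2$, this is Lemma~\ref{lem:simple}(1). If $k=\Q$, vary the spherical function at one further unramified prime. By the fundamental lemma and Lemma~\ref{lem:simple}(2), the identity is an identity of measures. Its atomic part is the identity with $R$ in place of $T$.

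We now have an identity between absolutely convergent sums of traces of unitary representations. Vary the spherical functions outside a finite set of places. By the Stone--Weierstrass theorem, the identity holds separately for each family of Satake parameters in $F_4(\C)$. Add the identities for the families that agree with $(c_w)$ almost everywhere. By Corollary~\ref{cor:one}, no term with $b(H,\varphi)\neq0$ contributes. Thus
\[
\sum_{\varsigma}d(\varsigma)\tr\varsigma(f^\Sigma)=0,
\]
where $\varsigma$ runs over the irreducible unitary representations of $G(\A^\Sigma)$ in the class.

The function $f^\Sigma$ is arbitrary away from $u$. By the linear independence of characters for absolutely convergent sums \cite[Lemma~6.1]{LL}, we may fix the components of $\varsigma$ away from $u$ to be those of $\sigma^\Sigma$. This leaves a sum over Iwahori-spherical representations $\varsigma_u$. It is finite, since the level and the infinitesimal characters are now fixed.

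By Casselman's formula \cite{Cas}, $\tr\varsigma_u(f_u)$ is the sum of the exponents of $\varsigma_u$ evaluated at $a$, times a nonzero factor depending only on $a$. Distinct unramified characters are linearly independent on the strictly dominant cone. Since $u$ is good, $c_u$ has trivial stabilizer in $W$. So an exponent of $\sigma_u^+$ occurs in it once, and occurs in no other irreducible representation. Its coefficient in our identity is $d(\sigma^\Sigma)$, which is therefore zero.
\end{proof}

\section{Proof of the main results}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\Sigma$ is empty, then $G=G^*$ by the Hasse principle, and Theorem~\ref{thm:split} applies. Otherwise \eqref{eq:hyp} holds.

For each $v\in\Sigma$, fix an irreducible representation of the compact group $G(k_v)$, with infinitesimal character $\lambda_v$, and take $\delta_v=1$. The left side of Theorem~\ref{thm:compare} is then the multiplicity of the tensor product of these representations with $\sigma^\Sigma$.

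By Theorem~\ref{thm:split}, only representations $\sigma^\eps$ contribute to the right side. By Proposition~\ref{prop:real}, their traces vanish unless, for each $v\in\Sigma$, the representation $\pi_v$ has weight $2n_v+12$ and $\lambda_v=\rho+n_ve_1$. This proves (1), and identifies the components at $\Sigma$ as $V(n_v\varpi_4)$.

In the remaining case take $\delta_v^*=\delta^+$, which satisfies \eqref{eq:match}. By Proposition~\ref{prop:real}, the right side counts the $\eps\in\cE$ such that $\eps_v=+$ for all $v\in\Sigma$ and $\sigma^\Sigma\simeq\bigotimes_{v\notin\Sigma}\sigma_v^{\eps_v}$. This proves (2).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:betti}]
The fundamental group is an arithmetic lattice \cite{Cor,GS}. It comes from a form $G$ of $F_4$ over a totally real field, which has rank one at a place $v_0$ and is compact at the other real places. Thus $\Sigma$ is the set of all real places, and \eqref{eq:hyp} holds.

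Choose $\pi$ of parallel weight $12$, square-integrable at some finite place $u_0$. Let $\eps\in\cE$ have minus signs exactly at $v_0$ and $u_0$, and let $\sigma^\Sigma$ be the finite part of $\sigma^\eps$. Take $\lambda_v=\rho$ for all $v\in\Sigma$. At the compact places take $\delta_v=1$ and $\delta_v^*=\delta^+$. At $v_0$, take $\delta_{v_0}$ from the last row of \eqref{eq:table}, and $\delta^*_{v_0}=\delta^-$.

By Theorem~\ref{thm:split} and Proposition~\ref{prop:real}, the right side of Theorem~\ref{thm:compare} is $-1$. Hence some automorphic representation $\sigma$ of $G$ is trivial at the compact places and has $\tr\sigma_{v_0}(f_{\delta_{v_0}})<0$. By \eqref{eq:index}, $\sigma_{v_0}$ is a module $A_{\mathfrak q}(0)$ with $q(L)$ odd. It has nonzero cohomology in the odd degree $8-q(L)$ \cite{VZ}.

Matsushima's formula gives a congruence quotient with nonzero cohomology in that degree. Rational cohomology injects into finite covers, so the same holds for a common finite cover of this quotient and the given manifold.
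\end{proof}

\end{document}
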